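\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wt}{\widetilde}
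\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{Cone}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\MT}{\mathsf{MT}}

\title[The realization problem for smooth varieties]{Periods in rational homotopy:\\ the realization problem for smooth varieties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which simply connected rational homotopy types are those of smooth complex algebraic varieties. To every Diophantine set $D\subset\QQ$ we attach a family of simply connected differential graded algebras $E_a$, $a\in\QQ$, of bounded finite dimension. All of them carry mixed Hodge structures as prescribed by Morgan's theorem, but $E_a$ is a model of a smooth variety if and only if $a\in D$. The obstruction comes from the periods $\zeta(3)$ and $\zeta(5)$, and when it vanishes a variety is built from mixed Tate motives. Together with the recent Diophantine definition of $\ZZ$ in $\QQ$, this shows that no algorithm recognizes the rational homotopy types of simply connected smooth varieties.
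\end{abstract}

\maketitle

\section{Introduction}

Sullivan's theory \cite{Su} turns the rational homotopy type of a simply connected space into a commutative differential graded algebra (dga), and Hodge theory restricts the dga's that arise from algebraic varieties. Compact K\"ahler manifolds are formal \cite{DGMS}. Morgan \cite{Mo} showed that the minimal model of a smooth variety carries a mixed Hodge structure. On $H^k$ it induces the one of Deligne \cite{De}, whose types $(p,q)$ satisfy $p,q\leq k\leq p+q$. Hain \cite{Ha} and Navarro \cite{Na} treated singular varieties. Cirici \cite{Ci} organized these results into a functor from varieties to the homotopy category of minimal mixed Hodge dga's.

The converse is the \textit{realization problem}: which dga's are models of smooth varieties? For spaces with a large fundamental group, further restrictions come from representation varieties and cohomology jump loci \cite{Ar,KM,DPS,BW}. They say nothing about simply connected spaces. For compact K\"ahler and projective manifolds, Voisin \cite{Voi1,Voi2} obtained restrictions on the cohomology algebra from polarizations. One might hope that the simply connected models of smooth varieties are described by Morgan's conditions together with a list of additional ones. Every simply connected finite complex has an explicit algebraic model, so such a list could in principle be checked.

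Our purpose is to show that there is no effective list of this kind. A set $D\subset\QQ$ is \textit{Diophantine} if it is the projection to the first coordinate of the set of rational zeros of a system of polynomials over $\QQ$. For every such $D$ we construct simply connected dga's $E_a$ of bounded finite dimension, computable from $a\in\QQ$ and satisfying Morgan's conditions, such that
$$E_a\text{ is a model of a smooth complex variety}\iff a\in D$$
(see Theorem \ref{main}). The case $D=\emptyset$ already disproves the converse of Morgan's theorem. Hilbert's tenth problem over $\QQ$ has recently received a negative answer \cite{OAI}, and Bhargava and Burungale \cite{BB} have shown that $\ZZ$ is Diophantine in $\QQ$. It follows that the realization problem is undecidable (see Corollary \ref{undec}). This corollary is the only place where the preprint \cite{BB} is used. To our knowledge these statements are new. They concern rational homotopy types, and we make no claim about integral homotopy types or about projective varieties.

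The mechanism is the following. The curve $C=\PP^1\setminus\{0,1,\infty\}$ has no moduli, and the mixed Hodge structure on its homotopy type is not split. Its extension classes involve the three lines of $H_1(C;\QQ)$ given by the punctures, while the rational homotopy type of $C$ does not see these lines. We design $E_a$ so that any smooth variety realizing it has $n$ rational maps to $C$, and so that $n$ sets of extension classes must satisfy prescribed linear relations. The positions of the punctures in homology then become the unknowns of a system of equations over $\QQ$.

Several ingredients come from earlier work. Forcing a subspace to be a Hodge substructure by making it an annihilator is an idea of Voisin and Deligne \cite{Voi1}. Recovering a curve from forms with vanishing product goes back to Castelnuovo and de Franchis, and to Arapura \cite{Ar} for logarithmic forms. Non-split mixed Hodge structures on simply connected homotopy types first appeared in \cite{CCM}. The beta function governs the metabelian part of Drinfeld's associator \cite{Dr}, and the comparison of a connection with its complex conjugate underlies Brown's single-valued periods \cite{Br}. The hypersurfaces of Section 4 are variants of the quadrics of \cite{ADF}. Hilbert's tenth problem has been applied to extension problems in rational homotopy by Manin \cite{Ma}.

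In Section 2 we encode Diophantine sets by linear conditions $\fs$ on power sums of linear forms, and attach to $\fs$ a dga $E(\fs,m)$. In Section 3 we show that if $E(\fs,m)$ is a model of a smooth variety, then $\fs$ has a rational solution (see Theorem \ref{necessity}). Section 4 is independent of the preceding ones. It realizes Tate motives over a smooth affine variety in the cohomology of smooth affine varieties, with a uniform shift (see Proposition \ref{geom}). In Section 5 we use this to build a variety from a solution (see Theorem \ref{sufficiency}), and we deduce the main results.

Varieties are connected and quasi-projective, and dga's are commutative and non-negatively graded. We write $\Aa(X)$ for Sullivan's algebra of rational forms on $X(\CC)$. A \textit{model} of $X$ is a dga connected to $\Aa(X)$ by quasi-isomorphisms.

\section{Diophantine Sets and Differential Graded Algebras}

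In this section we define the dga's to be studied. Each is a square-zero extension of a fixed algebra $A$ by a dg module placed in high degrees, and the equations are stored in the differential of the module.

\subsection{Power sums}
Let $H=\QQ e\oplus\QQ e'$ and $R=\Sym H$. For a basis $(\ell,\ell')$ of $H$ put
$$p_k(\ell,\ell')=\ell^k+\ell'^k+(-\ell-\ell')^k\in R_k.$$

\begin{defi}
A \textit{system of size $n\geq1$} is a pair $\fs=(\fs_3,\fs_5)$ of linear subspaces $\fs_k\subset R_k^{\oplus n}$. A \textit{solution} of $\fs$ is a family of bases $(\ell_i,\ell_i')$ of $H$, $1\leq i\leq n$, such that $(p_k(\ell_i,\ell'_i))_i\in\fs_k$ for $k=3,5$.
\end{defi}

\begin{lem}\label{dioph}
Let $D\subset\QQ$ be Diophantine. There are systems $\fs(a)$ of a fixed size $n$, computable from $a\in\QQ$, such that $\fs(a)$ has a solution if and only if $a\in D$.
\end{lem}
\begin{proof}
Introduce new unknowns and use $2zz'=(z+z')^2-z^2-z'^2$. We obtain linear forms $\Lambda_r$ such that $a\in D$ if and only if there is $z\in\QQ^n$ with $z_1=0$, $z_2=a$ and $\Lambda_r(1,(z_i)_i,(z_i^2)_i)=0$ for all $r$. Let $\fs_3$ consist of the families
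$$6(\kappa\, e^2e'+2\lambda_i\,ee'^2+\mu_i\,e'^3),\qquad 1\leq i\leq n,$$
with $\lambda_1=0$, $\lambda_2=a\kappa$ and $\Lambda_r(\kappa,(\lambda_i)_i,(\mu_i-\mu_1)_i)=0$. Let $\fs_5$ consist of the families in which the coefficient of $e^4e'$ does not depend on $i$.

Consider a solution. We have $p_3(\ell,\ell')=3\ell\ell'(-\ell-\ell')$, and the coefficient of $e^3$ vanishes. So for each $i$ the three forms are, in some order, $-2\beta_ie'$ and $\beta_ie'\pm(\alpha_ie+\gamma_ie')$, with $\alpha_i\beta_i\neq0$. Then
$$p_3=6\beta_ie'\big((\alpha_ie+\gamma_ie')^2-\beta_i^2e'^2\big),$$
and the coefficient of $e^4e'$ in $p_5$ is $10\alpha_i^4\beta_i$. Hence $\kappa=\alpha_i^2\beta_i\neq0$ and $\alpha_i^4\beta_i$ do not depend on $i$, and neither does $\beta_i$. With $z_i=\gamma_i/\alpha_i$ we get $\lambda_i=\kappa z_i$, so $z_1=0$, and $\mu_i-\mu_1=\kappa z_i^2$. Therefore $a\in D$. Conversely, given $z$, take $\alpha_i=\beta_i=1$ and $\gamma_i=z_i$.
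\end{proof}

\subsection{A quotient of the tensor algebra}
Let $U$ be the tensor algebra of $H$ and $\ff\subset U$ the free Lie algebra, with derived series $\ff\supset\ff'\supset\ff''$. Put $c=[e,e']$ and $\fc=UcU$, so that $U/\fc=R$. The adjoint action makes $\ff'/\ff''$ a free $R$-module on $c$. Define
$$\fz=\fc^3/(H\fc^3+\fc^3H).$$
The $R$-bimodule $\fc/\fc^2$ is free on $c$, and ideals of $U$ are free as one-sided modules. Hence $\fc^3/\fc^4\cong R^{\otimes4}$, and $u\otimes v\mapsto cucvc$ identifies $R\otimes R$ with $\fz$. Under this identification $1$ is the class of $c^3$, of degree $6$. Viewing $R$ as the polynomial functions on $H^\vee$, put
$$\wt b(\lambda,\mu)=b(-\lambda)+b(\lambda-\mu)+b(\mu)\in R\otimes R\qquad(b\in R).$$

\begin{lem}\label{action}
\begin{enumerate}[(1)]
\item A derivation $\partial$ of $\ff$ with $\partial H\subset\ff'$ acts on $\ff'/\ff''$ as multiplication by some $b_\partial\in R$, and on $\fz$ as multiplication by $\wt b_\partial$.
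\item A continuous automorphism of the completion $\wh\ff_\CC$ which is the identity modulo $\wh\ff'_\CC$ acts on the completion of $\ff'/\ff''$ by a series $\exp(b)$, and on that of $\fz$ by $\exp(\wt b)$.
\item The map $b\mapsto\wt b$ is zero on $R_1$, and injective on $R_3$ and $R_5$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\ff'$ acts trivially on $\ff'/\ff''$, the map induced by $\partial$ is $R$-linear. We have $\partial U\subset\fc$ and $\ff''\subset\fc^2$. So modulo $\fc^4$, the derivation acts on $cucvc$ only through the three factors $c$. On these, $\mathrm{ad}$ is multiplication by $-\lambda$, $\lambda-\mu$ and $\mu$ respectively. This proves (1), and (2) is proved in the same way. For $b$ odd, the equation $\wt b=0$ says that $b$ is additive, which gives (3).
\end{proof}

Let $\ov U=U_{\geq1}/(H\fc^3+\fc^3H+U_{\geq12})$. It contains $\fz_{\leq11}$. Let $\wt L=\QQ\oplus\ov U^{\oplus n}$ be the graded algebra in which different copies of $\ov U$ have product zero, and let $q_i:U\to\wt L$ be the algebra map onto $\QQ$ plus the $i$-th copy. For a system $\fs$, define
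$$\fr=\QQ\cdot(1,\dots,1)\oplus\wt\fs_3\oplus\wt\fs_5\subset\fz_{\leq11}^{\oplus n},\qquad L=\wt L/\fr .$$
The three summands of $\fr$ have degrees $6$, $9$ and $11$. They are killed by $\wt L_{\geq1}$, so $\fr$ is an ideal. The algebra $L=L_0\oplus\dots\oplus L_{11}$ is generated by $L_1$, and $L_{11}\neq0$. We keep the notation $q_i$ for the maps $U\to L$.

\subsection{The algebras $E(\fs,m)$}
Let $V$ have a basis $x_1,y_1,\dots,x_n,y_n,\theta_1,\dots,\theta_{22}$ of degree $1$, and let $V_i=\langle x_i,y_i\rangle$. Define dga's with zero differential
$$B=\Lambda V/(x_1y_1,\dots,x_ny_n),\qquad A=\QQ\oplus B^{\geq2}.$$
The algebra $A$ is generated in degrees $2$ and $3$, and its top degree is $h=n+22$. Put $\vartheta_j=\theta_{2j-1}\theta_{2j}$ for $1\leq j\leq11$, and
$$\omega=\sum_i x_i\otimes q_i(e)+y_i\otimes q_i(e')\in V\otimes L_1.$$
Then $\omega^2=0$ in $B\otimes L$. Define $\nu\in A^3\otimes\End L$ by $\nu(f)=\vartheta_{j+1}\,\omega f$ for $f\in L_j$, $j<11$, and $\nu(L_{11})=0$. Placing $L_j$ in cohomological degree $-2j$, we obtain a dg $A$-module
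$$M=(A\otimes L,\nu).$$

Let $\sigma_1,\dots,\sigma_r$ be the list formed by the non-zero monomials of $A$ of degrees $2$ and $3$, and by the sum of those of degree $2$. For $\sigma$ in this list let $M_\sigma=A\oplus A\varepsilon$, with $d\varepsilon=\sigma$. Put
$$\wh M=M\oplus\bigoplus_{s=1}^rM_{\sigma_s}[-s(h+30)].$$
Its summands occupy disjoint ranges of degrees, between $-22$ and $k_0=(r+1)(h+30)$. We always assume that $m\geq k_0+100$.

\begin{defi}
The dga $E(\fs,m)$ is the square-zero extension $A\oplus\wh M[-m]$.
\end{defi}

It is finite-dimensional, and it is zero in degree $1$. We say that a dga \textit{satisfies Morgan's conditions} if it carries a mixed Hodge structure, compatible with the product and the differential, whose types $(p,q)$ on $H^k$ satisfy $p,q\leq k\leq p+q$.

\begin{lem}\label{admissible}
For $m$ large in terms of $n$, every $E(\fs,m)$ satisfies Morgan's conditions.
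\end{lem}
\begin{proof}
Give $A^k$ weight $2k$, give $L_j$ weight $-6j$, and give $\varepsilon\in M_\sigma$ the weight of $\sigma$. Add to all weights of $\wh M$ an even integer close to $3m/2$. This is a grading of the dga by even weights, that is, a split Hodge--Tate structure. The degrees and the original weights of $\wh M$ are bounded in terms of $n$. So for $m$ large the weights in degree $k$ lie in $[k,2k]$.
\end{proof}

\subsection{Linear modules}
The next notion allows us to recover $M$ from the homotopy type of $E(\fs,m)$. Let $\Aa$ be a cohomologically connected dga over $\QQ$ or $\CC$, with $H^3(\Aa)$ identified with $A^3$ or $A^3\otimes\CC$.

\begin{defi}
A \textit{linear module} over $\Aa$ is a dg module $P=(\Aa\otimes L,\ d+N_1+N_2+\cdots)$, where
$$N_l\in\Aa^{2l+1}\otimes\bigoplus_j\Hom(L_j,L_{j+l})\quad\text{and}\quad[N_1]=\nu .$$
A \textit{window} of $\Aa$ is a linear module $P$ with a morphism $\xi:P[-m]\to\Aa$ whose cone has no cohomology in the degrees $q$ with $|q-m|\leq25$.
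\end{defi}

A linear module is an iterated cone of free modules. Hence linear modules and windows can be transported along quasi-isomorphisms of dga's, in both directions.

\begin{lem}\label{window}
\begin{enumerate}[(1)]
\item Let $\Aa_0\to\Aa$ be a morphism with $H^*(\Aa_0)=A$, and let $P$ be a linear module over $\Aa_0$. Assume that $\Aa\simeq\Aa_0\oplus P[-m]\oplus P'$ as $\Aa_0$-modules, with $H^q(P')=0$ for $q\leq m+25$. Then $\Aa\otimes_{\Aa_0}P$ is a window. In particular $E(\fs,m)$ has a window.
\item Assume that $\Aa$ has a grading by weights in an abelian group, and that $H^3(\Aa)$ is pure of weight $w$. Then the module of any window is isomorphic to the module of a window in which each $N_l$ has coefficients of weight $lw$.
\item Given two windows $P$ and $P'$, there is a morphism $g=1+g_1+g_2+\cdots:P\to P'$ with $g_l\in\Aa^{2l}\otimes\bigoplus_j\Hom(L_j,L_{j+l})$.
\end{enumerate}
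\end{lem}
\begin{proof}
For (1), note that $\Aa\otimes_{\Aa_0}P[-m]$ is the sum of $P[-m]$ and of a module with cohomology in degrees $\geq2m-44$.

We prove (2). Let $P_{>j}=\Aa\otimes L_{>j}$. Assume by descending induction that $L_{>j}$ has been graded so that $d$ and $\xi$ preserve weights on $P_{>j}$. The cone $Q$ of $P_{>j}[-m]\to\Aa$ is then graded by weights. The map $(P/P_{>j})[-m]\to Q$ has the same cone as $\xi$. So sending $f$ to the cocycle given by $df$ and $\xi f$ is an isomorphism $L_j\to H^{m-2j}(Q)$. Use it to grade $L_j$, and choose a homogeneous basis. The cocycle of a basis element $f$ becomes homogeneous after adding a coboundary. This amounts to adding an element of $P_{>j}$ to $f$ and changing $\xi$ by a homotopy which vanishes on $P_{>j}$. The class $[N_1]$ does not change, and the induction continues.

At the end $\nu$ preserves weights. Since $L_0$ is a line and $L_{j+1}=L_1L_j$, each $L_j$ is pure, of weight $w_0-jw$ for some $w_0$. This gives (2).

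We prove (3). The generators of $P[-m]$ lie in degrees where $\cone(\xi')$ has no cohomology. So there is $g=g_0+g_1+\cdots$ with $\xi'g$ homotopic to $\xi$. The component $g_0$ is closed, hence constant, and it commutes with $\nu$. It therefore commutes with left multiplication by $L_1$, and is a scalar. This scalar is non-zero, because $\xi$ is injective on the lowest cohomology group $L_{11}$ of $P[-m]$. Divide by it.
\end{proof}

We use Morgan's theorem in the following form. For (1) see also \cite{CG}. For the formulation of (2) in terms of minimal mixed Hodge dga's see \cite[\S5]{Ci}.

\begin{teo}[\cite{Mo}, \S\S6--10]\label{morgan}
Let $X$ be a smooth complex variety with $H^1(X;\QQ)=0$.
\begin{enumerate}[(1)]
\item The rational minimal model of $X$ has a grading by weights which splits the weight filtration on cohomology.
\item The complex minimal model $\Mm$ has a bigrading which splits the mixed Hodge structure on cohomology. There is a quasi-isomorphism from $\Mm$ to the $C^\infty$ logarithmic de Rham complex of $X$ which sends $\Mm^{p,q}$ into $F^p$.
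\end{enumerate}
\end{teo}

\section{The Period Obstruction}

Throughout this section $X$ is a smooth complex variety with model $E(\fs,m)$. In particular $H^k(X;\QQ)=A^k$ for $k\leq h$. We show that $A$ consists of logarithmic forms, and that these come from a product of copies of $C$ and $\Gm$. Comparing the window of $X$ with its complex conjugate then gives a solution of $\fs$.

\subsection{Weights}

\begin{lem}\label{top}
The mixed Hodge structure on $A^k$ is pure of type $(k,k)$.
\end{lem}
\begin{proof}
The lowest cohomology group of the summand $M_\sigma$ is a full cohomology group of $X$, of dimension one. Its annihilator in the degree of $\sigma$ is $\QQ\sigma$. Hence for each $\sigma$ in our list, $\QQ\sigma$ is a Hodge substructure, of some type $(w(\sigma),w(\sigma))$.

For a basis vector $v$ of $V$ put $w(v)=w(v\vartheta_j)-w(\vartheta_j)\in\ZZ$, where $v\vartheta_j\neq0$. This does not depend on $j$, because $(v\vartheta_j)\vartheta_k=(v\vartheta_k)\vartheta_j$. Let $\sigma=v_1\cdots v_l$ be a non-zero monomial with $l=2,3$. For suitable indices we have $\sigma\vartheta_{j_1}\cdots\vartheta_{j_l}=\prod_s(v_s\vartheta_{j_s})\neq0$. Therefore $w(\sigma)=\sum_s w(v_s)$.

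The sum of the monomials of degree $2$ spans a Hodge substructure, so they all have the same type. Hence all the $w(v)$ are equal to one integer $w$. The weights of $H^2(X)$ lie in $[2,4]$, so $2\leq4w\leq4$ and $w=1$. The lemma follows, since $A$ is generated in degrees $2$ and $3$.
\end{proof}

\subsection{Logarithmic forms}
Holomorphic $k$-forms with logarithmic poles at infinity are closed, and map isomorphically onto $F^kH^k$ \cite[3.2.13--14]{De}. By Lemma \ref{top} we obtain an injective algebra map $\rho:A_\CC\to\Omega^*_K$, where $K=\CC(X)$. We write $\vartheta_j$ for $\rho(\vartheta_j)$.

Since $\vartheta_j^2=0$, the form $\vartheta_j$ is decomposable, and spans $\Lambda^2\Pi_j$ for a plane $\Pi_j\subset\Omega^1_K$. Since $\prod_j\vartheta_j\neq0$, the eleven planes are in direct sum. A basis adapted to them shows that:
\begin{equation}\label{star}
\text{a form of degree }\leq10\text{ killed by all the }\vartheta_j\text{ is zero.}
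\end{equation}

\begin{lem}\label{factor}
There is an injective linear map $\varphi:V\to\Omega^1_K$ such that $\rho(v_1\cdots v_l)=\varphi(v_1)\cdots\varphi(v_l)$ for $l\geq2$. Each $\varphi(v)$ is a rational multiple of $\frac1{2\pi\ii}\dlog f$ for some $f\in K^\times$.
\end{lem}
\begin{proof}
Fix $v$ and put $\tau_j=\rho(v\vartheta_j)$, so that $\tau_j\vartheta_k=\tau_k\vartheta_j$. For $\alpha\in\Pi_j$ we get $\alpha\tau_j\vartheta_k=0$ for all $k$. Hence $\alpha\tau_j=0$ by \eqref{star}, and $\tau_j=\varphi_j\vartheta_j$ for a $1$-form $\varphi_j$. Moreover $\varphi_j-\varphi_k\in\Pi_j\oplus\Pi_k$. So for each $l$, the $\Pi_l$-component of $\varphi_j$ is the same for all $j\neq l$, and the components in a complement of $\bigoplus_l\Pi_l$ all agree. This gives a unique $\varphi(v)$ with $\tau_j=\varphi(v)\vartheta_j$ for all $j$. It is linear in $v$, and non-zero for $v\neq0$.

For $b\in A^k$ with $2\leq k\leq9$ we have $\rho(vb)\vartheta_j=\tau_j\rho(b)=\varphi(v)\rho(b)\vartheta_j$. Hence $\rho(vb)=\varphi(v)\rho(b)$. Taking $b=v'\vartheta_j$ and using \eqref{star} again gives $\rho(vv')=\varphi(v)\varphi(v')$. The formula follows in degrees $2$ and $3$, and so in all degrees. From $d\tau_j=d\vartheta_j=0$ and \eqref{star} we see that $\varphi(v)$ is closed.

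Let $X^\circ\subset X$ be a dense open subset on which all $\varphi(v)$ are regular. Consider
$$\iota:H^1(X^\circ;\QQ)\to H^3(X^\circ;\QQ)^{\oplus11},\qquad\alpha\mapsto(\alpha\vartheta_j)_j .$$
This is a morphism of mixed Hodge structures of type $(2,2)$. It is injective on $F^1$ by \eqref{star}. A non-zero Hodge substructure of $H^1(X^\circ)$ meets $F^1$, so $\iota$ is injective. The class $\iota[\varphi(v)]$ is rational and lies in $F^3$. By strictness, $[\varphi(v)]$ is rational and lies in $F^1$. Let $\varphi'$ be its logarithmic representative. The logarithmic forms $\varphi'\vartheta_j$ and $\tau_j$ are cohomologous, hence equal, and $\varphi'=\varphi(v)$ by \eqref{star}. Finally, a logarithmic $1$-form with integral periods is $\frac1{2\pi\ii}\dlog f$ for a rational function $f$.
\end{proof}

\begin{lem}\label{curves}
For each $i$ there is $t_i\in K$ such that $\varphi(V_i)$ is the rational span of $\frac1{2\pi\ii}\dlog t_i$ and $\frac1{2\pi\ii}\dlog(1-t_i)$.
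\end{lem}
\begin{proof}
Since $\varphi(x_i)\varphi(y_i)=0$, the corresponding functions are algebraically dependent. Hence $\varphi(V_i)$ is pulled back from a smooth projective curve, by a rational map. A holomorphic form on this curve would give a non-zero class in $H^1(X)=0$. So the curve is $\PP^1$, with a coordinate $t\in K$. Let $S\subset\PP^1$ be the set of poles of the forms in $\varphi(V_i)$. It suffices to show that every $1$-form $\eta$ on $\PP^1$ with simple poles in $S$ belongs to $\varphi(V_i)_\CC$. Indeed, then $|S|=3$, and we may normalize $S=\{0,1,\infty\}$.

We claim that $\eta\,\varphi(\theta_1)$ is regular along each prime divisor $\Delta\subset X$. Let $\mathrm{res}:V\to\CC$ be the residue along $\Delta$. If $\mathrm{res}=0$, then $t$ does not map $\Delta$ into $S$, and both factors are regular along $\Delta$.

Suppose that $\mathrm{res}(v')\neq0$ for some $v'$. For $v\in\ker(\mathrm{res})$ the form $\varphi(v')\varphi(v)$ is regular on $X$, so $\varphi(v)|_\Delta=0$. Apply this to a non-zero $v\in V_i\cap\ker(\mathrm{res})$. We find that $t$ is constant on $\Delta$, with some value $t_0\in\PP^1$. Write $\eta=\varphi(v)+\eta_0$, with $v\in(V_i)_\CC$ and $\eta_0$ regular at $t_0$. The form $\varphi(v)\varphi(\theta_1)$ is regular on $X$. The form $\eta_0\varphi(\theta_1)$ has no residue along $\Delta$, because $\eta_0|_\Delta=0$. This proves the claim.

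The form $\eta\,\varphi(\theta_1)$ is a combination of products of forms $\dlog f$, so it is logarithmic at infinity. Hence it equals $\rho(b)$ for some $b\in A^2_\CC$. Since $\rho$ is injective, $b\theta_1=bx_i=0$. Thus $b=v\theta_1$ with $v\in(V_i)_\CC$. Now $\eta-\varphi(v)$ is a multiple of $dt$ killed by $\varphi(\theta_1)$. As $\varphi(x_i)\varphi(\theta_1)\neq0$, we conclude that $\eta=\varphi(v)$.
\end{proof}

Put $W=C^n$ and $T=\Gm^{22}$. Let $u_a\in K^\times$ be such that $\varphi(\theta_a)$ is a rational multiple of $\frac1{2\pi\ii}\dlog u_a$. After shrinking $X^\circ$, the functions $t_i$ and $u_a$ define a morphism $X^\circ\to W\times T$. It is dominant, because $\rho(x_1\cdots x_n\theta_1\cdots\theta_{22})\neq0$. Define bases $(\ell_i,\ell_i')$ of $H$ by
\begin{equation}\label{bases}
\varphi(x_i)\,e+\varphi(y_i)\,e'=\tfrac1{2\pi\ii}\big(\ell_i\dlog t_i+\ell_i'\dlog(1-t_i)\big).
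\end{equation}
Through $\varphi$ we regard $\omega$ as a holomorphic $1$-form on $W$ with values in $L_1\otimes\CC$. Acting by left multiplication, it defines a flat connection $d+\omega$ on the trivial bundle with fibre $L_\CC$.

\subsection{Complex conjugation}

\begin{prop}\label{conjugate}
The connections $d+\omega$ and $d+\ov\omega$ on $W$ have isomorphic monodromy representations.
\end{prop}
\begin{proof}
By Lemma \ref{window}(1), the bigraded minimal model of $X$ has a window. By Lemmas \ref{top} and \ref{window}(2) we may assume that $N_l$ has type $(3l,3l)$. Push the window to the logarithmic complex, using Theorem \ref{morgan}(2). The image of $N_l$ has degree $2l+1$ and lies in $F^{3l}$, so it vanishes for $l\geq2$. The image of $N_1$ is a closed logarithmic form of type $(3,0)$ with class $\nu$. It is therefore $N:=\rho(\nu)$.

So $d+N$ defines a window of the complex de Rham algebra of $X$. The class $\nu$ is rational, so the conjugate $d+\ov N$ defines another one. By Lemma \ref{window}(3) there is a smooth form $g=1+g_1+\cdots$ on $X$ with
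\begin{equation}\label{gauge}
dg=gN-\ov Ng.
\end{equation}

Choose a subvariety of $X^\circ$ which is finite \'etale over a dense open subset $\{G\neq0\}$ of $W\times T$. The form $N$ is pulled back from $W\times T$, and \eqref{gauge} is linear in $g$. Averaging over the fibres, we obtain a solution of the same shape on $\{G\neq0\}$.

Write $G=\sum_\alpha G_\alpha(t)u^\alpha$, and let $\alpha$ be lexicographically least with $G_\alpha\neq0$. The map $\pi_1(W\setminus\{G_\alpha=0\})\to\pi_1(W)$ is onto. So there is a connected open set $O$, relatively compact in $W\setminus\{G_\alpha=0\}$, such that $\pi_1(O)\to\pi_1(W)$ is onto. Let $T_c\subset T$ be the compact torus $|u_a|=\epsilon_a$. For radii $\epsilon_1\ll\dots\ll\epsilon_{22}\ll1$ the term $G_\alpha u^\alpha$ dominates, and $G\neq0$ on $O\times T_c$.

On $T_c$ the forms $\varphi(\theta_a)$ are real, and form a basis of the invariant $1$-forms. Restrict $g$ to $O\times T_c$ and average it under rotations. It becomes a polynomial in the $\varphi(\theta_a)$ whose coefficients are forms on $O$. The component $L_j\to L_{j+l}$ of $g$ has degree $2l$, so its coefficient of $\vartheta_{j+1}\cdots\vartheta_{j+l}$ is a function. These functions are the components of a map $\gamma:O\to\End L_\CC$ with unipotent values. Taking the same coefficients in \eqref{gauge} gives $d\gamma=\gamma\omega-\ov\omega\gamma$. Hence the two connections are isomorphic over $O$, and the proposition follows.
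\end{proof}

\subsection{The beta function}
Let $(\ell,\ell')$ be a basis of $H$. Let $\mu:\pi_1(C)\to\wh U_\CC^\times$ be the monodromy of
$$d+\tfrac1{2\pi\ii}\big(\ell\dlog t+\ell'\dlog(1-t)\big)$$
at some base point. By Chen's theorem \cite{Ch}, $\mu$ extends to an isomorphism of complete Hopf algebras $\CC[[\pi_1(C)]]\to\wh U_\CC$. The same holds for the conjugate representation $\ov\mu$. So there is a $\CC$-linear automorphism $s$ of $\wh U_\CC$ with $s\mu=\ov\mu$. It preserves $\wh\ff_\CC$, and it is the identity modulo $\wh\ff'_\CC$, since the two forms have real periods.

\begin{lem}\label{beta}
In $\fz_{\leq11}\otimes\CC$ we have
$$s(c^3)=1+c_3\,\wt p_3(\ell,\ell')+c_5\,\wt p_5(\ell,\ell'),\qquad c_k=\frac{2\zeta(k)}{k(2\pi\ii)^k}.$$
\end{lem}
\begin{proof}
Let $\delta\in\pi_1(C)$ be the commutator of loops around $0$ and $1$. Write $\log\mu(\delta)\equiv\beta\cdot[\ell,\ell']$ modulo $\wh\ff''_\CC$, with $\beta\in\wh R_\CC$. Then $s$ acts on the completion of $\ff'/\ff''$ by $\ov\beta/\beta$.

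To compute $\beta$, use the representations
$$\ell\mapsto2\pi\ii\begin{pmatrix}a&-1\\0&0\end{pmatrix},\qquad\ell'\mapsto2\pi\ii\begin{pmatrix}b&0\\0&0\end{pmatrix}.$$
They kill $\ff''$, and the upper right entry of $\mu(\delta)$ is $(2\pi\ii)^2b\,\beta(2\pi\ii a,2\pi\ii b)$. A horizontal section $(v,1)$ satisfies $d(t^a(1-t)^bv)=t^{a-1}(1-t)^bdt$. So up to sign and the exponential of a linear form in $a,b$, this entry is Pochhammer's integral \cite[\S12.43]{WW}
$$\int_\delta t^{a-1}(1-t)^bdt=(1-e^{2\pi\ii a})(1-e^{2\pi\ii b})\frac{\Gamma(a)\Gamma(1+b)}{\Gamma(1+a+b)}.$$
By the reflection formula, and up to the same kind of factor,
$$\beta(2\pi\ii a,2\pi\ii b)=\big(\Gamma(1-a)\Gamma(1-b)\Gamma(1+a+b)\big)^{-1}.$$
Modulo its linear term, $\log\Gamma(1-x)=\sum_{k\geq2}\zeta(k)x^k/k$. The terms with $k$ even cancel in $\log(\ov\beta/\beta)$. So this series is a linear form plus $\sum_{k\geq3\text{ odd}}c_kp_k(\ell,\ell')$. Now apply Lemma \ref{action}.
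\end{proof}

\begin{teo}\label{necessity}
If $E(\fs,m)$ is a model of a smooth complex variety, then $\fs$ has a solution.
\end{teo}
\begin{proof}
Let $\mu_i$ and $s_i$ correspond to the bases \eqref{bases}. The monodromy of $d+\omega$ on the $i$-th factor of $\pi_1(W)$ is left multiplication by $q_i\mu_i$. By Proposition \ref{conjugate} there is $\gamma\in GL(L_\CC)$ with $\gamma\,q_i(u)\,\gamma^{-1}=q_i(s_iu)$ for all $i$ and all $u\in\wh U_\CC$, as operators on $L_\CC$.

By the definition of $\fr$ we have $\sum_iq_i(c^3)=0$ in $L$. Hence $\sum_iq_i(s_ic^3)=0$, that is, $(s_ic^3)_i\in\fr_\CC$. Take the components of degrees $9$ and $11$. Since $\zeta(3)$ and $\zeta(5)$ are non-zero, Lemmas \ref{beta} and \ref{action}(3) give $(p_k(\ell_i,\ell_i'))_i\in\fs_k\otimes\CC$ for $k=3,5$. These vectors are rational, so they lie in $\fs_k$.
\end{proof}

\section{Tate Motives and Smooth Affine Varieties}

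We now show how to add a Tate motive to the cohomology of a smooth affine variety. The motive that we shall use depends on a solution of $\fs$, whose height cannot be bounded. For this reason it is essential that the shift be uniform.

Denote by $\DM(Y)$ the stable $\infty$-category of motives with rational coefficients over a smooth variety $Y$ \cite{CD}. An object is \textit{Tate} if it is obtained from the $\QQ(q)$ by finitely many shifts and cones. For $Y$ over $\CC$, Betti realization \cite{Ay} followed by global sections gives an exact functor $\Gamma$ from $\DM(Y)$ to the derived category of $\Aa(Y)$-modules. It sends $\QQ(q)$ to $\Aa(Y)$, and motivic cohomology classes to their Betti classes.

\begin{prop}\label{geom}
Let $Y$ be a smooth affine complex variety. Let $\Rr,\Nn\in\DM(Y)$ be Tate, and let $\Psi\subset\Hom(\Rr,\Nn)$ be a finite-dimensional subspace. There is an integer $m_0$ with the following property. For all $m\geq m_0$ and all $\psi\in\Psi$, there is a morphism of smooth affine varieties $X\to Y$, inducing an isomorphism on $\pi_1$, such that
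$$\Aa(X)\simeq\Aa(Y)\oplus\Gamma(\cone\psi)[-m]$$
as $\Aa(Y)$-modules under $\Aa(Y)$.
\end{prop}

The proof occupies the rest of the section. All schemes are affine, smooth over $\CC$, not necessarily connected, and equipped with a morphism to $Y$. For a unit $u$ on such a scheme $Z$, let $\Aa(Z,u)$ be the anti-invariant part of the forms on the double cover $s^2=u$. Thus $\Aa(Z,1)\cong\Aa(Z)$.

\subsection{From motives to cubes}

\begin{lem}\label{cube}
There are integers $k,d,p$ with the following property. For all $\psi\in\Psi$ and $p'\in\{p,p+1\}$, the module $\Gamma(\cone\psi)[-p']$ is the total homotopy fibre of $\Aa(Z_\bullet)$, where $Z_\bullet$ is a commutative $k$-cube of schemes of dimension $\leq d$.
\end{lem}
\begin{proof}
Call \textit{finite complex} a pointed simplicial presheaf on smooth affine $Y$-schemes which is obtained from $Y$ by attaching finitely many cells $Z\times\Delta^i$. We use three standard facts.

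First, the motivic homotopy category of $Y$ is the localization of these presheaves at a set of maps between finite complexes \cite[\S\S2.3, 3.3]{AHW}. By the small object argument, a morphism between finite complexes is therefore represented by an actual map, after the target is replaced by an equivalent finite complex. Second, a stable morphism between finite complexes comes from an unstable one after suspension \cite[Theorem 5.2]{Voe}. Third, since $-1$ is a square in $\CC$, the category $\DM(Y)$ is the rationalization of the stable motivic homotopy category \cite[\S16.2]{CD}.

It follows by induction on cones that every Tate object is a shift and twist of the motive of a finite complex. Apply this to the duals of $\Nn$ and $\Rr$. After a common shift and twist they are the motives of finite complexes $\Ss$ and $\Ss'$. We may also assume that the duals of the elements of some basis of $\Psi$ are represented by maps $f_1,\dots,f_r:\Ss\to\Ss'$.

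After rescaling, $\psi$ has integer coordinates $n_1,\dots,n_r$. Choose a subdivided circle $\Sigma$ with a pointed simplicial map $\Sigma\to\bigvee_{j=1}^rS^1$ of degree $n_j$ on the $j$-th circle. Let $\Tt$ be the mapping cone of
$$\Sigma\wedge\Ss\longrightarrow\bigvee_jS^1\wedge\Ss\xrightarrow{\ (f_j)\ }S^1\wedge\Ss'.$$
Its motive is the dual of $\cone\psi$, up to a fixed shift and twist. So the cochains of its complex realization, relative to $Y$, are a fixed shift of $\Gamma(\cone\psi)$.

The number of cells of $\Tt$ depends on $\psi$. However, they are all of the form $Z\times\Delta^i$ with $Z$ in a fixed finite list and $i<k$, for a fixed $k$. Replacing coproducts by disjoint unions, we regard $\Tt$ as a split simplicial scheme of bounded dimension, without non-degenerate simplices in degrees $\geq k$. The totalization of $\Aa(\Tt_\bullet)$ is then the homotopy limit of $I\mapsto\Aa(\Tt_{|I|-1})$ over the non-empty subsets $I\subset\{1,\dots,k\}$ \cite[Lemma 1.2.4.17]{Lu}. Put $Z_I=\Tt_{|I|-1}$ and $Z_\emptyset=Y$. The total fibre of $\Aa(Z_\bullet)$ is the module of relative cochains shifted by $[-1]$. The second value of $p'$ is obtained from $S^1\wedge\Tt$, taking $k$ large enough for both.
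\end{proof}

\subsection{From cubes to double covers}

\begin{lem}\label{collapse}
Let $Z_\bullet$ be a $k$-cube of schemes of dimension $\leq d$, with compatible units $u$. There is a scheme $Z$ with a unit $u'$ such that $\Aa(Z,u')$ is the total fibre of $\Aa(Z_\bullet,u)$ shifted by $[-k]$. The dimension of $Z$ is bounded in terms of $k$ and $d$.
\end{lem}
\begin{proof}
We argue by induction on $k$. View $Z_\bullet$ as a morphism $Z^1_\bullet\to Z^0_\bullet$ of $(k-1)$-cubes, with structure maps $Z_I\to Z_J$ for $J\subset I$. Choose closed embeddings $Z^1_I\to\AAA^{2d+2}$. Together they give closed embeddings $Z^1_I\to\prod_{J\subset I}\AAA^{2d+2}$ which are natural in $I$. Multiplying $Z_I^0$ by this affine space, we may assume that $Z^1_I\to Z^0_I$ is a closed embedding.

For a closed embedding $Z^1\subset Z^0$, let $Z'\to\Gm$ be the deformation to the normal bundle, with special fibre over the point $t=1$. It is smooth and affine, it maps to $Z^0$, and it is functorial in the pair. With $G=\Gm\setminus\{1\}$, there is a natural commutative square
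$$\begin{matrix}Z^1\times G&\longrightarrow&Z^0\times G\\ \downarrow&&\downarrow\\ Z^1\times\Gm&\longrightarrow&Z'.\end{matrix}$$
The vertical maps are open embeddings. Their complements are the divisor $Z^1$ and its normal bundle in $Z^0$, and the bottom map is transverse to the latter. By the Thom isomorphism, $\Aa(-,ut)$ turns the square into a homotopy pull-back.

Now $\Aa(\Gm,t)\simeq0$ and $\Aa(G,t)\simeq\QQ[-1]$. The K\"unneth formula then identifies $\Aa(Z',ut)$ with the fibre of $\Aa(Z^0,u)\to\Aa(Z^1,u)$ shifted by $[-1]$, naturally in the pair. Apply the induction hypothesis to the $(k-1)$-cube $(Z'_\bullet,ut)$.
\end{proof}

\subsection{From double covers to varieties}

\begin{proof}[Proof of Proposition \ref{geom}]
By Lemmas \ref{cube} and \ref{collapse} there is a pair $(Z,u)$ of bounded dimension with $\Aa(Z,u)\simeq\Gamma(\cone\psi)[-p'-k]$. Multiplying its components by affine spaces, we make $Z$ equidimensional, of a fixed dimension. So for every $c$ beyond a bound which does not depend on $\psi$, there is a closed embedding of $Z$ over $Y$ into some $Y'=Y\times\AAA^b$, of pure codimension $c\geq2$. Let $f_1,\dots,f_l$ generate its ideal, and extend $u$ to a regular function on $Y'$. Define
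$$X=\{f_1y_1+\dots+f_ly_l=s^2-u\}\subset Y'\times\AAA^l\times\AAA^1 .$$

The map $X\to Y'$ is smooth. Indeed, at each point of $X$ either some $f_j$ is non-zero, or $s^2=u\neq0$. Over $Y'\setminus Z$ it is a locally trivial bundle of affine spaces. Over $Z$ it is the product of $\AAA^l$ with the double cover $s^2=u$. Since $c\geq2$, it induces an isomorphism on $\pi_1$. Comparing the Gysin triangles of $Z$ and of its preimage, we obtain a triangle
$$\Aa(Y)\longrightarrow\Aa(X)\longrightarrow\Aa(Z,u)[-2c]\longrightarrow\Aa(Y)[1].$$
The third term is $\Gamma(\cone\psi)[-m]$ with $m=p'+k+2c$, and all large $m$ are obtained in this way. This module is an iterated cone of free modules with generators in degrees within a fixed distance of $m$. The cohomology of $Y$ is bounded, so the last map is zero for $m$ large, and the triangle splits.
\end{proof}

\section{The Realization Problem}

We prove the converse of Theorem \ref{necessity}. A solution of $\fs$ makes $L$ into a mixed Tate motive over $W$. From it we obtain a linear module over a simply connected variety $Y$ with cohomology $A$, to which we apply Proposition \ref{geom}. In the first two subsections varieties are defined over $\QQ$.

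\subsection{The motive of a solution}
We recall the facts that we need from \cite{Le1}, \cite{DG} and \cite[Corollary 6.6.2]{Le2}. By Borel's theorem, $H^p(\Spec\QQ,\QQ(q))$ vanishes unless $p=q=0$, or $p=1$ and $q$ is positive and odd. For $S=\Spec\QQ$, $C$ or $W$, the iterated extensions of the $\QQ(j)$ form the heart $\MT(S)$ of a $t$-structure on Tate objects. It is a Tannakian category with a functorial weight filtration.

Passing to the associated graded identifies $\MT(\Spec\QQ)$ with the finite-dimensional graded modules over a graded pro-nilpotent Lie algebra $\fu$, generated in odd positive degrees. It identifies $\MT(C)$ with the graded modules over a semidirect product $\ff\rtimes\fu$, where $\ff$ is free on two elements $\ell,\ell'$ of degree $1$, dual to the units $t$ and $1-t$. The part of degree $j$ of a module is the multiplicity space of $\QQ(j)$. Elements of degree $1$ act through the extension classes between consecutive graded pieces.

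\begin{lem}\label{galois}
An element $\partial\in\fu_k$ acts on $\fz$ by zero if $k=1,2,4$. For $k=3,5$ it acts by $\chi_k(\partial)\,\wt p_k(\ell,\ell')$, where $\chi_k$ is a linear form on $\fu_k$.
\end{lem}
\begin{proof}
We use Lemma \ref{action}, which settles $k=1$. The map $\partial\mapsto b_\partial$ vanishes on commutators, hence in even degrees. The group $S_3$ of automorphisms of $C$ acts on $\ff\rtimes\fu$. It acts trivially on the quotient $\fu$, and permutes $\ell$, $\ell'$ and $-\ell-\ell'$. For $k\geq2$ the space $\ff_k$ acts trivially on $\ff'/\ff''$, so $b_\partial$ is $S_3$-invariant. The invariants of $R_3$ and $R_5$ are spanned by $p_3$ and $p_5$.
\end{proof}

Let $\ff$ act on $\QQ\oplus\ov U$ by left multiplication, and $\fu$ by derivations. This defines an object of $\MT(C)$ with a quotient $\QQ(0)$ and a subobject $\fz_{\leq11}$ pulled back from $\Spec\QQ$. Let $\Nn_W\in\MT(W)$ be the fibre product over $\QQ(0)$ of its pull-backs along the $n$ projections. This motive depends only on $n$.

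Now let $(\ell_i,\ell_i')$ be a solution of $\fs$. In the $i$-th factor, identify the generators $\ell,\ell'$ with $\ell_i,\ell_i'\in H$. This identifies the associated graded of $\Nn_W$ with $\wt L$. Identify $H^*(W\times T;\QQ)$ with $B$ by \eqref{bases} and by $\theta_a=\frac1{2\pi\ii}\dlog u_a$. The Betti class of the extension between consecutive graded pieces is then $\omega$.

\begin{lem}\label{submotive}
The subspace $\fr\subset\wt L$ is the associated graded of a subobject $\Rr_W\subset\Nn_W$. For fixed $n$, only finitely many isomorphism classes of motives $\Rr_W$ occur as $\fs$ and its solution vary.
\end{lem}
\begin{proof}
Put $z=(1,\dots,1)$ and $z_k=(\wt p_k(\ell_i,\ell'_i))_i\neq0$. By Lemma \ref{galois}, an element $\partial\in\fu_k$ with $k=3,5$ sends $z$ to $\chi_k(\partial)z_k$. All other actions of homogeneous elements of $\fu$ on $\fr$ vanish, by that lemma or for reasons of degree. Since we have a solution, $z_k\in\wt\fs_k$. So $\fr$ is a $\fu$-submodule of $\fz_{\leq11}^{\oplus n}$. It is the sum of $\langle z,z_3,z_5\rangle$, whose module structure is fixed, and of a bounded number of copies of $\QQ(9)$ and $\QQ(11)$.
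\end{proof}

\subsection{Passing to a simply connected base}
The variety $W\times T$ is the complement of $2n+22$ hyperplanes in $\AAA^h$. On each hyperplane choose a rational point which lies on no other. Blow up these points and remove the strict transforms of the hyperplanes. The result is a smooth affine variety $Y$, which is the union of $W\times T$ and of $2n+22$ disjoint divisors isomorphic to $\AAA^{h-1}$.

A meridian of each new divisor is a meridian of the corresponding hyperplane, so $Y(\CC)$ is simply connected. The equation of each hyperplane has order one along its own divisor and order zero along the others. Hence the residue maps in the Gysin sequences are onto. In Betti cohomology this gives $H^*(Y;\QQ)=A\subset B$, with $H^k$ of weight $2k$. In motivic cohomology it gives exact sequences
\begin{equation}\label{gysin}
0\to H^p(Y,\QQ(q))\to H^p(W\times T,\QQ(q))\to H^{p-1}(\Spec\QQ,\QQ(q-1))^{\oplus(2n+22)}\to0 .
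\end{equation}

\begin{lem}\label{extend}
There is a $\QQ$-linear functor $\Nn\mapsto\Nn^Y$, from the objects of $\MT(W)$ with graded pieces in degrees $0,\dots,11$ to the homotopy category of Tate objects of $\DM(Y)$, with the following property. For every solution of $\fs$, the module $\Gamma(\cone(\Rr_W^Y\to\Nn_W^Y))$ is a linear module over $\Aa(Y)$.
\end{lem}
\begin{proof}
Pull $\Nn$ back to $W\times T$ and regard it as a filtered object $\Nn_{11}\to\dots\to\Nn_0$ of $\DM(W\times T)$. Its $j$-th layer is a sum of copies of $\QQ(j)$. The symbol $\{u_{2j-1},u_{2j}\}$ is a morphism $\QQ\to\QQ(2)[2]$ with Betti class $\vartheta_j$. It defines an exact operation on filtered objects. For $i\geq j$ replace $\Nn_i$ by $\Nn_i(2)[2]$, and for $i<j$ replace it by the push-out of
$$\Nn_i\longleftarrow\Nn_j\longrightarrow\Nn_j(2)[2].$$
This twists the layers $i\geq j$ by $(2)[2]$ and multiplies the connecting map from layer $j-1$ to layer $j$ by the symbol. The other connecting maps between consecutive layers do not change. Apply these operations for $j=1,\dots,11$. The $j$-th layer becomes a sum of copies of $\QQ(3j)[2j]$.

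We claim that filtered objects with such layers, and their morphisms, extend uniquely to $Y$. In the filtered category, the group $\Ext^i$ from layer $j$ to layer $j+l$ is zero for $l<0$. For $l\geq0$ it is a sum of copies of $H^{2l+i}(-,\QQ(3l))$. By \eqref{gysin}, restriction from $Y$ is injective on this group, with cokernel a sum of copies of $H^{2l+i-1}(\Spec\QQ,\QQ(3l-1))$. By Borel's theorem the cokernel vanishes unless $l\geq2$ is even and $i=2-2l\leq-2$.

So the cone of the restriction map on complexes of morphisms has cohomology only in degrees $\leq-2$. This property passes to extensions. Restriction is therefore bijective on $\Ext^0$ and $\Ext^1$ between all filtered objects with such layers, and the claim follows by induction on the length. Let $\Nn^Y$ be the underlying object of the extension.

The cone of $\Rr_W^Y\to\Nn_W^Y$ is filtered, with layers $L_j\otimes\QQ(3j)[2j]$. Since $H^3(Y)=H^3(W\times T)$, its connecting maps have Betti classes $\vartheta_{j+1}\omega$, up to signs which can be absorbed in the $L_j$. Applying $\Gamma$ gives a linear module.
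\end{proof}

\subsection{The homotopy type}

\begin{teo}\label{sufficiency}
For every $n$ there is $m_0$ such that, for all $m\geq m_0$ and every system $\fs$ of size $n$ which has a solution, $E(\fs,m)$ is a model of a simply connected smooth affine complex variety.
\end{teo}
\begin{proof}
For $k=2,3$, each class of $H^k(W\times T;\QQ)$ is the Betti class of a combination of symbols. The residues of this combination in \eqref{gysin} can be cancelled by symbols containing a constant, whose Betti classes are zero. Hence $H^k(Y,\QQ(k))\to H^k(Y;\QQ)$ is onto. Fix a linear section, so that each $\sigma_s$ of degree $k$ gives a morphism $\QQ(-k)[-k]\to\QQ$.

Let $\psi$ be the direct sum of $\Rr_W^Y\to\Nn_W^Y$ and of these morphisms, the $s$-th one being shifted by $[-s(h+30)]$. By Lemma \ref{submotive} there are finitely many possibilities for the source of $\psi$, and the target is fixed. Morphism spaces in $\MT(W)$ are finite-dimensional, so in each case $\psi$ lies in a fixed finite-dimensional space.

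Extend scalars to $\CC$ and apply Proposition \ref{geom}. For $m\geq m_0$, with $m_0$ depending only on $n$, we obtain a simply connected smooth affine variety $X\to Y$ with
$$\Aa(X)\simeq\Aa(Y)\oplus\wh P[-m]$$
as modules. By Lemma \ref{extend}, $\wh P$ is the sum of a linear module $P$ and of the shifted cones of the classes $\sigma_s$. It remains to identify the dga $\Aa(X)$.

Let $\Mm_Y\to\Mm_X$ be the map of minimal models, and regard $\wh P$ as a semifree $\Mm_Y$-module. Grade $\Mm_X$ by weights, using Theorem \ref{morgan}(1). For $k\leq h+1$ the group $H^k(X)=A^k$ has weight $2k$. By induction on the degree of the generators, $\Mm_X^k$ has weights $\geq2k$ in this range. So for $k\leq h$, the elements of degree $k$ and weight $2k$ are closed. Send them to their classes, and send all other homogeneous elements to zero. This defines a morphism of dga's $\pi:\Mm_X\to A$, whose composite with $\Mm_Y\to\Mm_X$ is a quasi-isomorphism.

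By Lemma \ref{window}(1), the module $\Mm_X\otimes_{\Mm_Y}P$ is a window. By Lemma \ref{window}(2) it is isomorphic to one in which $N_l$ has weight $6l$ and degree $2l+1$. Then $\pi(N_1)=\nu$, and $\pi(N_l)=0$ for $l\geq2$. Hence $A\otimes_{\Mm_Y}P\cong M$. The cones of the $\sigma_s$ clearly give the $M_{\sigma_s}$. We obtain a quasi-isomorphism $\wh P\to\wh M$ of $\Mm_Y$-modules.

The free algebra $\Aa'=\Sym_{\Mm_Y}(\wh P[-m])$ now maps to both $\Aa(X)$ and $E(\fs,m)$. Both maps restrict to quasi-isomorphisms on $\Mm_Y\oplus\wh P[-m]$, and the higher symmetric powers lie in degrees $\geq2m-44$. So $\Aa'\to\Aa(X)$ has a relative Sullivan model whose new generators have degrees $\geq2m-45$. The algebra $E(\fs,m)$ vanishes in degrees $>m+k_0$, and $m+k_0<2m-45$. Sending the new generators to zero gives a quasi-isomorphism from this model of $X$ to $E(\fs,m)$.
\end{proof}

We can now prove the main result.

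\begin{teo}\label{main}
Let $D\subset\QQ$ be a Diophantine set. There are simply connected dga's $E_a$ over $\QQ$, of bounded finite dimension and computable from $a\in\QQ$, which all satisfy Morgan's conditions, and for which the following are equivalent:
\begin{enumerate}[(i)]
\item $E_a$ is a model of a smooth complex variety.
\item $E_a$ is a model of a simply connected smooth affine complex variety.
\item $a\in D$.
\end{enumerate}
\end{teo}
\begin{proof}
Take $n$ and $\fs(a)$ as in Lemma \ref{dioph}. Fix $m$ large enough for Lemma \ref{admissible} and Theorem \ref{sufficiency}, and let $E_a=E(\fs(a),m)$. Then (i) implies (iii) by Theorem \ref{necessity}, and (iii) implies (ii) by Theorem \ref{sufficiency}. The remaining implication is trivial.
\end{proof}

Taking $D=\emptyset$ we obtain:

\begin{cor}
There is a simply connected finite complex with a model satisfying Morgan's conditions, of Hodge--Tate type, which is not rationally equivalent to any smooth complex variety.
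\end{cor}

The last statement uses the theorem of Bhargava and Burungale that $\ZZ$ is a Diophantine subset of $\QQ$ \cite[Theorem A]{BB}.

\begin{cor}\label{undec}
No algorithm decides whether a simply connected finite-dimensional dga over $\QQ$ is a model of a smooth complex variety. This remains true for dga's of bounded dimension, for a sufficiently large bound, which satisfy Morgan's conditions. Likewise, no algorithm decides whether a simply connected finite simplicial complex has the rational homotopy type of a smooth complex variety.
\end{cor}
\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is a non-recursive set $D\subset\ZZ$ which is Diophantine over $\ZZ$. By \cite{BB} it is Diophantine over $\QQ$. The first two assertions follow from Theorem \ref{main}.

For the last one, $E_a$ is a model of a simply connected finite complex \cite{Su}, and such a complex can be found by search. Enumerate finite simplicial complexes $Q$ together with a proof that $\pi_1(Q)$ is trivial, and with a finitely generated Sullivan algebra mapping to $\Aa(Q)$ and to $E_a$. Stop when both maps are isomorphisms on cohomology up to a degree exceeding by two both $\dim Q$ and the top degree of $E_a$. This search terminates, and $E_a$ is a model of the resulting complex.
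\end{proof}

\end{document}
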